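\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{maintheo}{Theorem}
\renewcommand{\themaintheo}{\Alph{maintheo}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Avar}{A_{\mathrm{var}}}
\newcommand{\Arel}{A_{\mathrm{rel}}}
\newcommand{\Along}{A_{\mathrm{long}}}

\title{The sharp threshold for random groups in the temperature model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In Gromov's temperature model each cyclically reduced word $w$ in $n$ generators becomes a relator independently with probability $(2n-1)^{-(1-d)|w|}$, so the presentation has density $d$ at all lengths at once. We prove that the resulting group is infinite with positive probability if and only if $d<\frac12$, which answers a question of Gromov and Ollivier. The threshold is the same for arbitrary probabilities depending on the length. The result follows from an Isoperimetric Inequality, with the optimal constant, for random presentations in which the ratios of the lengths of relators are unbounded. In place of the local-global principle for hyperbolicity, the proof uses planar separators and a weighted entropy that accounts for repeated relators.
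\end{abstract}

\maketitle

\section{Introduction}

In \cite{Odr19} Odrzyg\'o\'zd\'z extended the Isoperimetric Inequality for random groups to a class of non-planar diagrams and used it to find the sharp threshold for Property (T) in the hexagonal model. He was motivated by the same question for the Gromov density model, where the threshold is now known to be $\frac14$ by the work of Ashcroft \cite{Ash22} and Oppenheim \cite{Opp26}. In these models all relators have the same length. The Isoperimetric Inequality of Gromov and Ollivier \cite{Gro93,Oll04,Oll07} then shows that the groups are infinite at densities $<\frac12$, and it is the starting point for studying their geometry.

This paper concerns the model in which relators of all lengths are drawn together. It was proposed by Gromov \cite{Gro00}. It involves no limit: each value of the parameter gives a single probability measure on groups. For this model even the first question, whether the group can be infinite, has remained open.

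Fix a set $S$ of $n\ge2$ generators and let $F$ be the free group on $S$. Put $q=2n-1$. All logarithms are to base $q$. Let $W_\ell$ be the set of cyclically reduced words of length $\ell\ge1$. We have $|W_\ell|=q^\ell+n+(-1)^\ell(n-1)\ge q^\ell$.

\begin{defi}[temperature model]\label{Def:model}
Let $\mathbf p=(p_\ell)_{\ell\ge1}$ be a sequence in $[0,1)$. Form a set $R$ by including, for every $\ell$, each word of $W_\ell$ with probability $p_\ell$, all choices being independent. A \emph{random group in the model $\mathcal T(n,\mathbf p)$} is the group $G=\langle S\mid R\rangle$. The \emph{density} of $\mathbf p$ is
\[
d(\mathbf p)=1+\limsup_{\ell\to\infty}\frac{\log p_\ell}{\ell}.
\]
For $d\in(0,1)$, the \emph{temperature model at density $d$} is the case $p_\ell=q^{-(1-d)\ell}$. The number $1/(1-d)$ plays the role of the temperature.
\end{defi}

The following problem goes back to \cite{Gro00} and is discussed in Ollivier's list of open problems \cite[Section IV.k]{Oll05}.

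\begin{prob}\label{Prob:main}
Is a random group in the temperature model at density $d<\frac12$ infinite with positive probability?
\end{prob}

One cannot ask for probability one, because the generators themselves may be drawn as relators. We know of no earlier proof for any $d>0$. Our first theorem solves the problem for every sequence $\mathbf p$.

\begin{maintheo}\label{Main:threshold}
Let $G=\langle S\mid R\rangle$ be a random group in the model $\mathcal T(n,\mathbf p)$.
\begin{enumerate}
\item If $d(\mathbf p)<\frac12$, then with positive probability the presentation is aspherical and $G$ is infinite, torsion-free and non-amenable.
\item If $d(\mathbf p)\ge\frac12$, then almost surely $|G|\le2$. In the temperature model $G$ is then almost surely trivial.
\end{enumerate}
\end{maintheo}

Part (2) follows from known facts on cogrowth and is proved in Section \ref{Sec:collapse}. Part (1) is proved in Section \ref{Sec:isoperimetric}, using Sections \ref{Sec:prelim}, \ref{Sec:pictures} and \ref{Sec:scales}. It needs only the following property of the set of relators.

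\begin{defi}
A random set $R\subseteq\bigcup_\ell W_\ell$ is \emph{$d$-sparse} if the sets $R\cap W_\ell$ are independent, and for all distinct words $w_1,\dots,w_j$
\[
\Prob(w_1,\dots,w_j\in R)\le q^{-(1-d)(|w_1|+\dots+|w_j|)}.
\]
\end{defi}

The \emph{area} $A(D)$ of a diagram $D$ is the sum of the lengths of the relators labeling its faces. Our second theorem is the Isoperimetric Inequality for sparse sets.

\begin{maintheo}\label{Main:iso}
Let $0\le d<\frac12$ and $0<\varepsilon<1-2d$, and let the integer $L$ be large enough in terms of $n,d,\varepsilon$. Let $R$ be a $d$-sparse random set, finite or infinite, with no words of length $\le L$. With probability at least $1-2/L$ the presentation $\langle S\mid R\rangle$ has the following properties.
\begin{enumerate}
\item Every reduced van Kampen diagram $D$ satisfies
\[
|\partial D|\ge(1-2d-\varepsilon)A(D).
\]
\item There is no reduced spherical diagram.
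\item For every $t\ge1$, at most $q^{(\frac12+\varepsilon)t}$ reduced words of length $t$ represent the identity.
\end{enumerate}
\end{maintheo}

The constant $1-2d$ is optimal already for a single length $\ell$, where two relators can share a subword of length almost $2d\ell$.

For a single length, assertions (1) and (3) are theorems of Ollivier \cite{Oll07,Oll05b}. His local-global principle \cite[Theorem 60]{Oll05} allows lengths with bounded ratios; see also Tsai \cite{Tsa21} for models with relators of length at most $\ell$. Infinite random presentations have been treated by taking one random quotient after another \cite{Gro03,Oll04}. This requires each length to be very large in terms of the group constructed so far. Arbitrary lengths were handled by Champetier \cite{Cha95} for two relators and by Ol'shanskii \cite{Ols92} for any fixed number of relators. Theorem \ref{Main:iso} extends Ol'shanskii's hyperbolicity theorem from a fixed number of relators to every density below $\frac12$ (Corollary \ref{Cor:finite}).

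Together with Oppenheim's theorem, our results show that the temperature model produces infinite Kazhdan groups. The proof is in Section \ref{Sec:T}.

\begin{cor}\label{Cor:T}
In the temperature model at density $0<d<\frac12$, with positive probability $G$ is an infinite group of cohomological dimension $2$ that is not finitely presentable and has no nontrivial amenable quotient. If $d>\frac14$, then almost surely $G$ has Property \emph{(T)}, and each of its affine isometric actions on a real $L^p$-space, $1\le p<\infty$, has a fixed point.
\end{cor}

We do not determine whether these infinite groups have Property (T) when $d\le\frac14$.

Let us describe the difficulty in Theorem \ref{Main:iso} and the idea of the proof. In the temperature model every relator is a subword of longer relators, so the usual small cancellation conditions fail at every density. A first moment estimate handles diagrams whose faces carry distinct relators. If relators repeat, the number of diagrams grows with the area, while the probability bound depends only on the distinct relators. For a single length one avoids this by reducing to diagrams with boundedly many faces. Here a long face may be surrounded by arbitrarily many copies of the same short relators.

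We retain the cutting strategy of \cite{Oll07} and \cite[Section 2]{Odr19}: a diagram is cut into much smaller pieces, at a loss which is summable over the scales. However, we also cut through the long faces, and we regard their fragments as unknown words. The statement proved by induction bounds the number of values that these unknowns can take. One unknown may occur many times, so we measure the set of values by an entropy weighted by multiplicities. This quantity is subadditive under cutting. It also drops by the expected amount when some of the unknowns are required to be relators.

\section{Preliminaries}\label{Sec:prelim}

\subsection{Diagrams}
The presentation complex of $\langle S\mid R\rangle$ has one $2$-cell for each word of $R$. A \emph{van Kampen diagram} is a finite contractible planar $2$-complex, with a base point on its boundary and a combinatorial map to the presentation complex. We write $|\partial D|$ for the length of its boundary path. A \emph{spherical diagram} is a cellulation of the $2$-sphere with such a map.

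Each side of a face has a \emph{position} $(r,i)$, meaning that it corresponds to the $i$-th letter of $r\in R$. A diagram is \emph{reduced} if no edge has the same position on both of its sides. By van Kampen's lemma, every word representing the identity is the boundary word of a reduced van Kampen diagram.

\subsection{Weighted entropy}
We write $H$ for Shannon entropy to base $q$. All random variables to which it is applied take finitely many values. For a tuple $x=(x_1,\dots,x_v)$ and $J\subseteq\{1,\dots,v\}$, put $x_J=(x_j)_{j\in J}$.

\begin{defi}
Let $m=(m_1,\dots,m_v)$ be a vector of nonnegative integers and let $J_t=\{j:m_j\ge t\}$ for $t=1,2,\dots$. The \emph{weighted entropy} of a random tuple $X=(X_1,\dots,X_v)$ is
\[
H_m(X)=\sum_{t\ge1}H(X_{J_t}).
\]
For a finite set $\Omega$ of $v$-tuples, let $h_m(\Omega)$ be the maximum of $H_m(X)$ over all random tuples $X$ with values in $\Omega$. We put $h_m(\emptyset)=-\infty$.
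\end{defi}

Thus $h_m(\Omega)\ge0$ whenever $\Omega\ne\emptyset$. We allow $v=0$, in which case a nonempty $\Omega$ consists of the empty tuple and $h_m(\Omega)=0$. If all $m_j$ equal $1$, then $h_m(\Omega)=\log|\Omega|$.

The function $m\mapsto H_m(X)$ is the Lov\'asz extension \cite{Lov83} of the entropy. The next lemma is standard; its part (b) is a form of Shearer's inequality \cite{CGFS86}.

\begin{lem}\label{Lem:entropy}
Let $M\ge\max_jm_j$.
\begin{enumerate}
\item[(a)] If $m_1\ge\dots\ge m_v$, then $H_m(X)=\sum_jm_jH(X_j\mid X_1,\dots,X_{j-1})$.
\item[(b)] $H_{m+m'}(X)\le H_m(X)+H_{m'}(X)$.
\item[(c)] If $\Omega\subseteq\Omega_1\cup\dots\cup\Omega_N$, then $h_m(\Omega)\le\max_ah_m(\Omega_a)+M\log N$.
\item[(d)] Deleting some coordinates, both from $m$ and from the tuples of $\Omega$, does not increase $h_m(\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
The chain rule and the fact that conditioning reduces entropy give
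\[
H(X_J)\ge\sum_{j\in J}H(X_j\mid X_1,\dots,X_{j-1}),
\]
with equality if $J$ is an initial segment. Summing over $J=J_t$ proves (a). It also shows that for arbitrary $m$ the formula in (a) is a lower bound for $H_m(X)$. To obtain (b), order the coordinates so that $m+m'$ is nonincreasing, and use the equality for $m+m'$ and the lower bound for $m$ and $m'$.

For (c), let $Z$ be the least $a$ with $X\in\Omega_a$. Then $H(X_{J_t})\le H(X_{J_t}\mid Z)+\log N$, and at most $M$ of the sets $J_t$ are nonempty. For (d), extend each shortened tuple to a tuple of $\Omega$. This cannot decrease any of the entropies $H(X_{J_t})$.
\end{proof}

The randomness of $R$ enters the proof of Theorem \ref{Main:iso} only through the following lemma.

\begin{lem}\label{Lem:restriction}
Let $R$ be $d$-sparse. Let $\Theta$ be a fixed set of tuples $(y_1,\dots,y_v)$ of words with $|y_j|=\ell_j$, and let $I\subseteq\{1,\dots,v\}$. Denote by $\Theta^R$ the set of $y\in\Theta$ for which the words $y_j$, $j\in I$, are pairwise distinct elements of $R$. Let $M\ge\max_jm_j$ and $s>0$. With probability at least $1-Mq^{-s}$,
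\[
h_m(\Theta^R)\le h_m(\Theta)-(1-d)\sum_{j\in I}m_j\ell_j+Ms.
\]
\end{lem}

\begin{proof}
We may assume that $\Theta\ne\emptyset$. Below, $t$ ranges over the at most $M$ indices with $J_t\ne\emptyset$. Let $X$ attain $h:=h_m(\Theta)$, let $\mu$ be its law, and let $\mu_t$ be the law of $X_{J_t}$. We first check the optimality condition
\begin{equation}\label{Eq:optimal}
-\sum_t\log\mu_t(y_{J_t})\le h\qquad\text{for every }y\in\Theta,
\end{equation}
which is analogous to the classical one for channel capacity. For $0<\theta<1$ let $\nu=(1-\theta)\mu+\theta\delta_y$, and let $\nu_t$ be its marginals. The maximality of $h$ and Gibbs' inequality give
\begin{align*}
h\ge\sum_tH(\nu_t)&=(1-\theta)\sum_t\E\bigl[-\log\nu_t(X_{J_t})\bigr]-\theta\sum_t\log\nu_t(y_{J_t})\\
&\ge(1-\theta)h-\theta\sum_t\log\nu_t(y_{J_t}).
\end{align*}
Hence $-\sum_t\log\nu_t(y_{J_t})\le h$. Letting $\theta\to0$ proves \eqref{Eq:optimal}.

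Let $Z_t$ be the $\mu_t$-measure of the set of tuples whose coordinates indexed by $I\cap J_t$ are pairwise distinct elements of $R$. Put $a_t=\sum_{j\in I\cap J_t}\ell_j$. Since $R$ is $d$-sparse, $\E Z_t\le q^{-(1-d)a_t}$. By Markov's inequality, with probability at least $1-Mq^{-s}$ we have
\[
\log Z_t\le s-(1-d)a_t\qquad\text{for all }t.
\]
Fix such an $R$ and suppose that $\Theta^R\ne\emptyset$. By \eqref{Eq:optimal} all $Z_t$ are positive. Let $Y$ be a random tuple in $\Theta^R$. Applying Gibbs' inequality with the normalized restriction of $\mu_t$, we get
\[
H(Y_{J_t})\le\E\bigl[-\log\mu_t(Y_{J_t})\bigr]+\log Z_t.
\]
Sum over $t$, and use \eqref{Eq:optimal} and the identity $\sum_ta_t=\sum_{j\in I}m_j\ell_j$.
\end{proof}

\section{Collapse at densities $\ge\frac12$}\label{Sec:collapse}

Here we prove the easier half of Theorem \ref{Main:threshold}. The argument adapts Ollivier's proof of the triviality of random quotients above the critical density \cite{Oll04}. For a normal subgroup $N$ of $F$, let $N_t$ be the set of reduced words of length $t$ in $N$. The \emph{cogrowth exponent} of $N$ is $\eta(N)=\limsup_t\frac1t\log|N_t|$.

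\begin{theorem}[Kesten, Grigorchuk, Cohen \cite{Kes59,Gri80,Coh82}]\label{Thm:cogrowth}
If $N$ is a nontrivial normal subgroup of $F$, then $\frac12<\eta(N)\le1$. Moreover, $\eta(N)=1$ if and only if $F/N$ is amenable.
\end{theorem}

\begin{prop}\label{Prop:collapse}
Suppose that $d=d(\mathbf p)>0$. Almost surely the following holds in the model $\mathcal T(n,\mathbf p)$: if a normal subgroup $N$ contains $R$ and $\eta(N)>1-d$, then all letters of $S\cup S^{-1}$ have the same image in $F/N$. In particular, $|F/N|\le2$.
\end{prop}

\begin{proof}
Fix distinct $a,b\in S$, and fix a sequence of lengths $\ell$ along which $1+\frac1\ell\log p_\ell$ tends to $d$. For every $T\ge1$ choose a residue class modulo $T$ containing infinitely many of these lengths. Call a nonempty word $w$ a \emph{$T$-ending} if $|w|$ lies in this class and $b^{-1}wa$ is reduced. Call a set $U$ of reduced words of length $T$ \emph{large} if $|U|>q^{(1-d)T}$ and all its words begin with $a$ and end with $b^{-1}$.

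Let $U$ be large and let $w$ be a $T$-ending. The $|U|^j$ words $u_1\cdots u_jw$ with $u_i\in U$ are cyclically reduced of length $\ell=jT+|w|$. Along the chosen lengths in our residue class, $p_\ell|U|^j\to\infty$. So almost surely $R$ contains such a word for some $j$. There are countably many pairs $(U,w)$, hence almost surely this holds for all of them.

Now let $N$ be as in the statement. For $u\in N_t$, $t\ge1$, and $c\in\{a,b\}$, there is a letter $e$ such that $ceue^{-1}c^{-1}$ is reduced, since at most three letters are excluded. Multiply one such word with $c=a$ by one with $c=b$. This gives $|N_t|^2$ words of length $T=2t+8$ in $N$, which form a large set for a suitable $t$. It follows that $N$ contains every $T$-ending.

Given letters $x,y$, choose a letter $z\notin\{x^{-1},y^{-1}\}$ and extend $zxz$ to a $T$-ending $w_1zxzw_2$. Then $w_1zyzw_2$ is a $T$-ending too, so $x=y$ in $F/N$.
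\end{proof}

\begin{proof}[Proof of Theorem \ref{Main:threshold}(2)]
Almost surely $R\ne\emptyset$. By Theorem \ref{Thm:cogrowth} its normal closure $N$ satisfies $\eta(N)>\frac12\ge1-d(\mathbf p)$, so Proposition \ref{Prop:collapse} applies. In the temperature model $R$ almost surely contains a word of odd length, and then the common image of the letters is trivial.
\end{proof}

\section{Pictures and their decompositions}\label{Sec:pictures}

It is convenient to cut the duals of diagrams, known as pictures. We need a version in which some of the discs carry arbitrary words. In this section $R$ is any set of cyclically reduced words, and we fix $d\in[0,\frac12)$ and an integer $\lambda\ge1$.

\begin{defi}[picture]\label{Def:picture}
A \emph{picture} $P$ over $R$ consists of the following data.
\begin{itemize}
\item Finitely many disjoint closed discs in the sphere, called \emph{tiles}. A tile of \emph{length} $\ell\ge1$ has $\ell$ marked boundary points, called \emph{slots}. They are numbered $1,\dots,\ell$ in one of the two cyclic directions.
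\item Pairwise disjoint simple arcs, called \emph{strings}. Each joins two distinct slots and is otherwise disjoint from the tiles. A slot need not lie on a string.
\item A partition of the strings into \emph{bands}. A band of \emph{width} $w$ and \emph{sign} $\sigma=\pm1$ consists of strings joining slot $i+t$ of one tile to slot $j+\sigma t$ of a second, possibly equal, tile, for $0\le t<w$. The numbers of slots are not read cyclically here.
\item A \emph{name} for each tile. It is either a word of $R$ or one of the \emph{variables} $1,\dots,v$, where $v\ge0$ and each variable is used.
\item A reduced word $x_j$, called the \emph{value}, for each variable $j$. Different variables may have equal values. The value of a name $r\in R$ is $r$ itself.
\end{itemize}
The length of a tile must equal the length of the value of its name, and its $i$-th slot \emph{carries} the $i$-th letter of this value. We impose two conditions.
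\begin{enumerate}
\item[(P1)] If a string in a band of sign $\sigma$ joins slots carrying $s$ and $s'$, then $s'=s^\sigma$.
\item[(P2)] No string joins two slots which have the same number and lie on tiles with the same name.
\end{enumerate}
\end{defi}

Let $\Avar(P)$ and $\Arel(P)$ be the total lengths of the tiles named by variables and by relators, respectively. Their sum is the \emph{area} $A(P)$. Define the \emph{cancellation} and the \emph{dimension} of $P$ by
\[
\gamma(P)=\sum_{\text{bands}}\max(\text{width}-\lambda,0),\qquad
\dim P=\Avar(P)+d\,\Arel(P)-\gamma(P).
\]
The dimension is the naive guess for the logarithm of the number of ways to choose the words. Subtracting $\lambda$ allows us to ignore narrow bands.

\begin{defi}
The \emph{type} $\tau$ of $P$ consists of the lengths $|x_1|,\dots,|x_v|$, the vector $m=(m_1,\dots,m_v)$, where $m_j$ is the number of tiles named $j$, and the integers $\Arel(P)$ and $\gamma(P)$.
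\end{defi}

The type determines the area and the dimension, which we also denote by $A(\tau)$ and $\dim\tau$. It does not record the strings or the relators used.

\begin{defi}[subdivision]
Let $k\ge2$ be an integer, and call a relator \emph{long} if its length exceeds $k$. The \emph{$k$-subdivision} of $P$ is obtained as follows. Consider each tile whose name $a$ is a variable or a long relator, and let $\ell$ be its length. Split $\{1,\dots,\ell\}$ into $\lceil\ell/k\rceil$ consecutive intervals whose lengths differ by at most one, with the longer ones first. Replace the tile by disjoint smaller discs inside it, one for each interval, bearing the slots of that interval renumbered from $1$. These new tiles are called \emph{blocks}. The $j$-th of them is named by a new variable $(a,j)$, whose value is the corresponding subword of the value of $a$. Finally, split the bands at the points of subdivision.
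\end{defi}

Tiles with the same name are subdivided in the same way, and (P1) and (P2) are preserved. All tiles of the subdivision have length at most $k$. A block either is an undivided variable tile or has length at least $k/3$.

We use the following form of the planar separator theorem.

\begin{theorem}[Diks, Djidjev, S\'ykora, Vr\v{t}o \cite{DDSV93}]\label{Thm:separator}
There is an absolute constant $C_0$ with the following property. Every simple planar graph with $N\ge2$ vertices, all of degree at most $k$, has a set of at most $C_0\sqrt{kN}$ edges whose removal leaves only components with at most $2N/3$ vertices.
\end{theorem}

\begin{lem}\label{Lem:cut}
There is an absolute constant $C_1$ such that the following holds for all integers $2\le k\le K$. Let $P$ be a picture, and let $\Along$ be the total length of its tiles named by long relators. By erasing some bands one can split the $k$-subdivision of $P$ into pictures $P_1,\dots,P_c$, each of area at most $K$, so that $\sum_jA(P_j)=A(P)$ and
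\[
\sum_j\dim P_j\le\dim P+(1-d)\Along+\Bigl(\frac\lambda k+C_1\sqrt{\frac kK}\Bigr)A(P).
\]
\end{lem}

\begin{proof}
Put $A=A(P)$. There are at most $A/k$ points of subdivision. Each splits at most one band in two, which lowers $\gamma$ by at most $\lambda$. Turning the long relators into variables raises $\Avar+d\Arel$ by $(1-d)\Along$. So it remains to split the subdivision by erasing bands of total width at most $C_1A\sqrt{k/K}$.

Consider the graph with a vertex at each slot and at the center of each tile of the subdivision. Its edges are the strings and the radii joining each center to the slots of its tile. It is simple and planar, it has at most $2A$ vertices, and its degrees are at most $k$.

Following Lipton and Tarjan \cite{LT80}, apply Theorem \ref{Thm:separator} repeatedly to components with more than $K/2$ vertices, until none is left. When a component with $N$ vertices is split, charge $C_0\sqrt{k/N}$ to each of its vertices. The successive values of $N$ for a given vertex exceed $K/2$ and decrease by a factor of at least $3/2$. Its total charge is therefore at most $8C_0\sqrt{k/K}$. Thus the number $e$ of removed edges is at most $16C_0A\sqrt{k/K}$.

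Call a tile \emph{damaged} if at least half of its radii were removed. Put each damaged tile in a class of its own. Divide the other tiles into classes according to the component containing their center. An undamaged tile has more than half of its slots in that component, so each class has total length at most $K$.

Erase all strings joining different classes. They form whole bands. At most $2e$ of them meet damaged tiles. For each of the others, a removed edge lies on the path formed by the string and the two adjacent radii, and these paths are edge-disjoint. So at most $3e$ strings are erased, and we can take $C_1=48C_0$.
\end{proof}

\section{Entropy of pictures at all scales}\label{Sec:scales}

We now show that, up to a small error, the dimension bounds the weighted entropy of the set of possible values of the variables. Let $R$ be $d$-sparse with no words of length $\le L$. Throughout this section $L$ is large in terms of $n$. Put
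\[
\lambda=\lceil\sqrt L\rceil,\qquad k_0=L,\quad k_{i+1}=\lfloor k_i^{1.1}\rfloor,\qquad
\varepsilon_0=L^{-1/25},\quad\varepsilon_{i+1}=\varepsilon_i+k_i^{-1/25}.
\]
Since $k_{i+1}\ge2^{25}k_i$, we have
\begin{equation}\label{Eq:sums}
\varepsilon_i\le3L^{-1/25}\quad\text{for all }i,\qquad\sum_{i\ge0}\frac1{k_i}\le\frac2L.
\end{equation}

\begin{defi}
A picture is \emph{of level $i$} if its area is at most $k_{i+1}$, all its tiles have length at most $k_i$, and all its variable tiles have length at least $k_i^{0.9}$. For a type $\tau$, let $\Omega_i(\tau)$ be the set of tuples of values $(x_1,\dots,x_v)$ of all pictures over $R$ of level $i$ and type $\tau$. We write $h(\Omega_i(\tau))$ for $h_m(\Omega_i(\tau))$, where $m$ is the vector of multiplicities in $\tau$.
\end{defi}

The set $\Omega_i(\tau)$ depends only on the relators of length at most $k_i$.

\begin{prop}\label{Prop:main}
With probability at least $1-2/L$, for all $i\ge0$ and all types $\tau$,
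\begin{equation}\label{Eq:main}
h(\Omega_i(\tau))\le\dim\tau+\varepsilon_iA(\tau).
\end{equation}
\end{prop}

We begin with level $0$, where the statement is deterministic. The ordering of names by multiplicity used here comes from the proof of the Isoperimetric Inequality for a single length \cite{Oll04,Oll05}.

\begin{lem}\label{Lem:base}
Inequality \eqref{Eq:main} holds for $i=0$.
\end{lem}

\begin{proof}
Assume that $\Omega_0(\tau)\ne\emptyset$, and let $A$ and $\gamma$ be the area and the cancellation of $\tau$. A picture of level $0$ has only variable tiles, so $\dim\tau=A-\gamma$. The number of tiles is at most $AL^{-0.9}\le L^{0.2}$. Renumber the variables so that $m_1\ge\dots\ge m_v$. In each picture of type $\tau$, list the tiles in the order of their names.

Erase the bands of width at most $\lambda$, which does not change the type. At most $A/\lambda$ bands remain. The pairs of slots joined by a band are determined by two slots, a width and a sign. So the number of possible lists of bands is at most
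\[
(2A^3+1)^{A/\lambda}\le L^{4A/\lambda}.
\]

Fix a list that occurs, and let $X$ be a random tuple of reduced words satisfying (P1) for this list. Order the pairs $(j,t)$, with $1\le t\le|X_j|$, lexicographically. Give slot $t$ of each tile named $j$ a weight, equal to the entropy of the $t$-th letter of $X_j$ conditioned on all earlier letters. By Lemma \ref{Lem:entropy}(a), $H_m(X)$ is the total weight of all slots.

As the words are reduced, the first slot of a tile has weight at most $\log(q+1)\le2$, and every other slot has weight at most $1$. By (P2), the two ends of a string correspond to different pairs $(j,t)$. By (P1), the end with the later pair has weight $0$. There are at least $\gamma$ strings, and they are disjoint. Hence
\[
H_m(X)\le A-\gamma+AL^{-0.9}.
\]
Lemma \ref{Lem:entropy}(c) now gives
\[
h(\Omega_0(\tau))\le\dim\tau+AL^{-0.9}+L^{0.2}\,\frac{4A}{\lambda}\log L\le\dim\tau+\varepsilon_0A.\qedhere
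\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:main}]
Fix $i\ge0$ and write $k=k_i$. We will define an event $\mathcal E_i$, of probability at least $1-1/k$, on which \eqref{Eq:main} at level $i$ implies \eqref{Eq:main} at level $i+1$. By Lemma \ref{Lem:base} and \eqref{Eq:sums}, this suffices.

\medskip
\textbf{Step 1: records.}
Let $P$ be a picture of level $i+1$. Its area is at most $k^{1.21}$, and its variable tiles have length at least $k_{i+1}^{0.9}>k^{0.98}$. Let $x_1,\dots,x_v$ be the values of its variables, and let $r_1,\dots,r_u$ be the distinct relators of length $>k$ that occur in it. Put
\[
y(P)=(x_1,\dots,x_v,r_1,\dots,r_u).
\]
We refer to the corresponding names by the numbers $1,\dots,v+u$. Let $m^+$ be the vector of their multiplicities in $P$.

Apply Lemma \ref{Lem:cut} with $K=k_{i+1}$. Every block has length greater than $k^{0.98}$. So all the pieces are of level $i$, and the total number of blocks is at most
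\[
b:=k^{0.23}.
\]
Let $P_1,\dots,P_g$ be the pieces containing blocks, and $P_{g+1},\dots,P_c$ the other pieces. In each piece, number the variables $(a,j)$ that occur there in lexicographic order. The \emph{record} $\rho$ of this decomposition consists of:
\begin{itemize}
\item the numbers $v,u,g$, the lengths of the words of $y(P)$, and the vector $m^+$;
\item for each $j\le g$, the list, with repetitions, of the names of the blocks in $P_j$, and the numbers $\Arel(P_j)$ and $\gamma(P_j)$.
\end{itemize}
A record contains no words. It determines $\Along$ and the types $\tau_1,\dots,\tau_g$ of $P_1,\dots,P_g$.

Consider all records arising in this way from all possible sets of relators. They form a non-random set. Each is encoded by at most $10b$ integers between $0$ and $k^2$, so the number $N$ of records satisfies
\begin{equation}\label{Eq:records}
\log N\le10b\log(k^2+2)\le k^{1/4}.
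\end{equation}

\medskip
\textbf{Step 2: the event $\mathcal E_i$.}
Let $\rho$ be a record. Any tuple $y$ of reduced words with the $v+u$ lengths prescribed by $\rho$ assigns a subword to each block name. Let $\Theta(\rho)$ be the set of those $y$ such that, for every $j\le g$, the tuple of subwords assigned to the variables of the $j$-th piece lies in $\Omega_i(\tau_j)$. Let $\Theta^R(\rho)$ be the subset in which the last $u$ words are distinct elements of $R$. If $\rho$ is a record of a picture $P$ over $R$, then
\begin{equation}\label{Eq:cover}
y(P)\in\Theta^R(\rho).
\end{equation}

The set $\Theta(\rho)$ depends only on the relators of length at most $k$. The last $u$ words are longer than $k$, and the relators of these lengths are independent of the shorter ones. We may therefore condition on the relators of length at most $k$ and apply Lemma \ref{Lem:restriction} with $M=b$ and $s=k^{1/3}$. Let $\mathcal E_i$ be the event that
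\begin{equation}\label{Eq:event}
h_{m^+}(\Theta^R(\rho))\le h_{m^+}(\Theta(\rho))-(1-d)\Along+bk^{1/3}
\end{equation}
for every record $\rho$. By \eqref{Eq:records}, the probability that $\mathcal E_i$ fails is at most $bq^{k^{1/4}-k^{1/3}}\le1/k$.

\medskip
\textbf{Step 3: the estimate.}
Suppose that $\mathcal E_i$ holds and that \eqref{Eq:main} holds at level $i$. Let $\tau$ be a type with $\Omega_{i+1}(\tau)\ne\emptyset$, and put $A=A(\tau)$. If $A\le k^{0.98}$, then a picture of level $i+1$ and type $\tau$ has no variables and is also of level $i$, so we are done. Assume from now on that $A>k^{0.98}$.

Let $P$ be a picture over $R$ of level $i+1$ and type $\tau$, decomposed as in Step 1, with record $\rho$. Let $Y$ be a random tuple in $\Theta(\rho)$, and let $Y'$ be the tuple of its subwords indexed by all block names. The name $(a,j)$ occurs in the subdivision with multiplicity $m^+_a$. Denoting the vector of these multiplicities by $m'$, we thus have $H_{m^+}(Y)=H_{m'}(Y')$. Moreover, $m'$ is the sum of the multiplicity vectors of $P_1,\dots,P_g$, extended by zeros. Lemma \ref{Lem:entropy}(b) and the inductive hypothesis give
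\[
h_{m^+}(\Theta(\rho))\le\sum_{j\le g}h(\Omega_i(\tau_j))\le\sum_{j\le g}\bigl(\dim P_j+\varepsilon_iA(P_j)\bigr).
\]
For $j>g$, the existence of $P_j$ shows that the set $\Omega_i$ of its type is nonempty. So $\dim P_j+\varepsilon_iA(P_j)\ge0$ by the inductive hypothesis. We may therefore extend the last sum to all pieces, and Lemma \ref{Lem:cut} yields
\[
h_{m^+}(\Theta(\rho))\le\dim\tau+(1-d)\Along+(\varepsilon_i+\beta)A,
\qquad\beta:=\frac\lambda k+C_1\sqrt{\frac k{k_{i+1}}}.
\]
Combining this with \eqref{Eq:event}, we get
\[
h_{m^+}(\Theta^R(\rho))\le\dim\tau+(\varepsilon_i+\beta)A+bk^{1/3}.
\]

By \eqref{Eq:cover}, the set $\Omega_{i+1}(\tau)$ is covered by the projections to the first $v$ coordinates of the sets $\Theta^R(\rho)$, where $\rho$ runs over the records of such pictures $P$. Lemma \ref{Lem:entropy}(c),(d) and \eqref{Eq:records} give
\[
h(\Omega_{i+1}(\tau))\le\dim\tau+(\varepsilon_i+\beta)A+bk^{1/3}+bk^{1/4}.
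\]
Since $A>k^{0.98}$, the sum of the last two terms is at most $k^{-0.4}A$. Since $\lambda\le2\sqrt k$, we have $\beta=O(k^{-1/20})$ with an absolute implied constant. Hence $\beta+k^{-0.4}\le k^{-1/25}$, which proves \eqref{Eq:main} at level $i+1$.
\end{proof}

\section{The Isoperimetric Inequality at densities $<\frac12$}\label{Sec:isoperimetric}

To apply Proposition \ref{Prop:main} to a diagram, we need to know that its dual has few bands. Mark the vertices of degree at least $3$, the vertex of each face at which its relator starts, and the base point if there is one. An \emph{arc} is an edge-path without backtracking between marked vertices, all of whose interior vertices are unmarked.

\begin{lem}\label{Lem:arcs}
Let $D$ be a spherical or van Kampen diagram with $f\ge1$ faces. Suppose that no vertex other than the base point has degree $1$. Then the edges of $D$ are partitioned into at most $4f$ arcs.
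\end{lem}

\begin{proof}
The $1$-skeleton is a connected graph in the sphere with at most $f+1$ complementary regions. By Euler's formula $\sum_x(\deg x-2)\le2f-2$. So the vertices of degree at least $3$ contribute at most $2f-1$ to this sum, and their degrees add up to at most $6f-3$. There are at most $f+1$ other marked vertices, each of degree at most $2$. The number of arcs is half the sum of the degrees of the marked vertices.
\end{proof}

Relators are cyclically reduced, so the assumption on degrees holds for spherical diagrams, for diagrams homeomorphic to a disc, and for van Kampen diagrams with a reduced boundary word.

\begin{proof}[\textbf{Proof of Theorem \ref{Main:iso}}]
Assume that the conclusion of Proposition \ref{Prop:main} holds. Put $\kappa=1-2d-\varepsilon>0$, and take $L$ so large that
\[
\delta:=3L^{-1/25}+4\lambda/L\le\varepsilon/2.
\]

\textbf{Assertions (1) and (2).}
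Let $D$ be a reduced diagram homeomorphic to a disc or a sphere, with area $A$ and with $I$ interior edges. Place a tile inside each face, named by its relator, and draw a string across each interior edge. The strings crossing one arc form a band satisfying (P1). Condition (P2) holds because $D$ is reduced. We obtain a picture $P$ without variables. As $D$ has at most $A/L$ faces, Lemma \ref{Lem:arcs} gives
\[
\gamma(P)\ge I-4\lambda A/L.
\]
The picture $P$ is of level $i$ for all large $i$. By \eqref{Eq:main} we have $0\le dA-\gamma(P)+\varepsilon_iA$, and so
\[
I\le(d+\delta)A.
\]
For a sphere $I=A/2$, which is impossible since $d+\delta<\frac12$. For a disc we get $|\partial D|=A-2I\ge\kappa A$. A general van Kampen diagram is made of discs joined at vertices or by trees. Summing over these discs proves (1).

\textbf{Assertion (3).}
Let $w$ be a reduced word of length $t\ge1$ representing the identity, and let $D$ be a reduced van Kampen diagram for $w$. It has at least one face, so by (1) its area $A$ satisfies $L<A\le t/\kappa$.

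Form a picture as before, with one more tile placed in the outer region. This tile is named by a variable with value $w$. Now draw strings across all $(t+A)/2$ edges of $D$. Condition (P2) still holds, since only one tile bears the new name. By Lemma \ref{Lem:arcs} the resulting picture $P$ satisfies
\[
\gamma(P)\ge(t+A)/2-4\lambda A/L.
\]

Let $i$ be the least index with $k_i\ge t/\kappa$. It depends only on $t$, and $i\ge1$. For large $L$ we have
\[
t>\kappa k_{i-1}\ge\kappa k_i^{10/11}\ge k_i^{0.9}.
\]
Also $t,A\le k_i$ and $2k_i\le k_{i+1}$. So $P$ is of level $i$. Its type $\tau$ has a single variable, of multiplicity one, and \eqref{Eq:main} gives
\begin{align*}
\log|\Omega_i(\tau)|&\le t+dA-\gamma(P)+\varepsilon_i(t+A)\\
&\le(\tfrac12+\delta)t-(\tfrac12-d-\delta)A\le(\tfrac12+\tfrac\varepsilon2)t.
\end{align*}
For given $t$, the type is determined by the two integers $A$ and $\gamma(P)$, both at most $t/\kappa$. Since $t>\kappa L$ and $L$ is large, the number of types is at most $(t/\kappa+1)^2\le q^{\varepsilon t/2}$. Summing over the types proves (3).
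\end{proof}

\begin{lem}\label{Lem:consequences}
Let $\varepsilon<\frac12$. If a presentation $G=\langle S\mid R\rangle$ satisfies assertions (2) and (3) of Theorem \ref{Main:iso}, then it is aspherical, and $G$ is torsion-free, non-amenable and infinite.
\end{lem}

\begin{proof}
A $2$-complex with no reduced spherical diagram is diagrammatically reducible, and hence aspherical \cite{Ger87}. A group with a finite-dimensional classifying space is torsion-free. If $R$ is empty, then $G=F$. Otherwise the cogrowth exponent is at most $\frac12+\varepsilon<1$, so $G$ is non-amenable by Theorem \ref{Thm:cogrowth}. In particular, it is infinite.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Main:threshold}(1)}]
Choose $d$ with $\max(d(\mathbf p),0)<d<\frac12$, and put $\varepsilon=\frac12-d$. Take $L$ large enough for Theorem \ref{Main:iso}, and such that $L>2$ and $p_\ell\le q^{-(1-d)\ell}$ for all $\ell>L$. The event that $R$ has no word of length $\le L$ has probability $\prod_{\ell\le L}(1-p_\ell)^{|W_\ell|}>0$. Conditioned on this event, $R$ is $d$-sparse. By Theorem \ref{Main:iso} and Lemma \ref{Lem:consequences}, the conclusion holds with conditional probability at least $1-2/L$.
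\end{proof}

\begin{rem}
One can also define the temperature model by drawing from all nonempty reduced words. The threshold is the same. For $d\ge\frac12$ this only adds relators. For $d<\frac12$, replace every relator by its cyclic reduction. For each $j\ge1$, a word of $W_\ell$ is the cyclic reduction of exactly $(q-1)q^{j-1}$ reduced words of length $\ell+2j$. Since $\sum_jq^{j-2(1-d)j}$ converges, we obtain a model $\mathcal T(n,\mathbf p')$ with $d(\mathbf p')=d$, and Theorem \ref{Main:threshold} applies.
\end{rem}

\begin{cor}\label{Cor:finite}
Let $0\le d<\frac12$, and let $L$ be large in terms of $n$ and $d$. Let $\ell_1,\dots,\ell_N>L$ be any integers such that, for every $\ell$, at most $q^{d\ell}$ of them equal $\ell$. Choose words $r_j\in W_{\ell_j}$ uniformly and independently. With probability at least $1-2/L$, the group $\langle S\mid r_1,\dots,r_N\rangle$ is torsion-free and non-elementary hyperbolic.
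\end{cor}

\begin{proof}
The probability that $j$ given distinct words of length $\ell$ are all drawn is at most $(q^{d\ell}/|W_\ell|)^j$. So the set $\{r_1,\dots,r_N\}$ is $d$-sparse. Theorem \ref{Main:iso}(1) gives a linear isoperimetric inequality for a finite presentation, and hence hyperbolicity. The rest follows from Lemma \ref{Lem:consequences}.
\end{proof}

\section{Property (T) in the temperature model at densities $>\frac14$}\label{Sec:T}

Recall that a random group in the Gromov model at density $d$ and length $\ell$ is given by a uniformly chosen set of $\lfloor q^{d\ell}\rfloor$ relators from $W_\ell$. The following result is used only for the last sentence of Corollary \ref{Cor:T}.

\begin{theorem}[{Oppenheim \cite[Theorems 1.1 and 1.2]{Opp26}}]\label{Thm:Oppenheim}
Let $\frac14<d<1$ and $1\le p_0<\infty$. With probability tending to $1$ as $\ell\to\infty$, a random group in the Gromov model at density $d$ has Property \emph{(T)}, and each of its affine isometric actions on a real $L^p$-space with $1\le p\le p_0$ has a fixed point.
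\end{theorem}

\begin{proof}[Proof of Corollary \ref{Cor:T}]
Since $d>0$, almost surely $R$ is infinite and contains a word of odd length. If $F/N$ is an amenable quotient of $G$, then $\eta(N)=1>1-d$ by Theorem \ref{Thm:cogrowth}. By Proposition \ref{Prop:collapse}, almost surely all such quotients are trivial.

By Theorem \ref{Main:threshold}, with positive probability $G$ is infinite and its presentation is aspherical. Then $H_2(G;\mathbb Z)$ is the kernel of a homomorphism from the free abelian group on $R$ to $\mathbb Z^n$, so it has infinite rank. Hence $G$ has cohomological dimension $2$ and is not finitely presentable.

Finally, let $\frac14<d'<d$. With probability tending to $1$ as $\ell\to\infty$, the set $R\cap W_\ell$ has at least $\lfloor q^{d'\ell}\rfloor$ elements. A uniformly chosen subset of that size is then distributed as in the Gromov model at density $d'$, and $G$ is a quotient of the group it defines. The properties in Theorem \ref{Thm:Oppenheim} pass to quotients. Letting $\ell\to\infty$, we see that for each integer $p_0$ the group $G$ has them almost surely. It remains to intersect these countably many events.
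\end{proof}

\begin{thebibliography}{DDSV93}

\bibitem[Ash22]{Ash22} C. J. Ashcroft, \emph{Random groups do not have Property (T) at densities below 1/4}, arXiv:2206.14616.

\bibitem[Cha95]{Cha95} C. Champetier, \emph{Propri\'et\'es statistiques des groupes de pr\'esentation finie}, Adv. Math. 116 (1995), 197--262.

\bibitem[CGFS86]{CGFS86} F. R. K. Chung, R. L. Graham, P. Frankl and J. B. Shearer, \emph{Some intersection theorems for ordered sets and graphs}, J. Combin. Theory Ser. A 43 (1986), 23--37.

\bibitem[Coh82]{Coh82} J. M. Cohen, \emph{Cogrowth and amenability of discrete groups}, J. Funct. Anal. 48 (1982), 301--309.

\bibitem[DDSV93]{DDSV93} K. Diks, H. N. Djidjev, O. S\'ykora and I. Vr\v{t}o, \emph{Edge separators of planar and outerplanar graphs with applications}, J. Algorithms 14 (1993), 258--279.

\bibitem[Ger87]{Ger87} S. M. Gersten, \emph{Reducible diagrams and equations over groups}, in: Essays in Group Theory, Math. Sci. Res. Inst. Publ. 8, Springer, 1987, 15--73.

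\bibitem[Gri80]{Gri80} R. I. Grigorchuk, \emph{Symmetrical random walks on discrete groups}, in: Multicomponent Random Systems, Dekker, 1980, 285--325.

\bibitem[Gro93]{Gro93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, Geometric Group Theory, Vol. 2, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem[Gro00]{Gro00} M. Gromov, \emph{Spaces and questions}, Geom. Funct. Anal., Special Volume (2000), Part I, 118--161.

\bibitem[Gro03]{Gro03} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003), 73--146.

\bibitem[Kes59]{Kes59} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959), 336--354.

\bibitem[LT80]{LT80} R. J. Lipton and R. E. Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980), 615--627.

\bibitem[Lov83]{Lov83} L. Lov\'asz, \emph{Submodular functions and convexity}, in: Mathematical Programming: The State of the Art, Springer, 1983, 235--257.

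\bibitem[Odr19]{Odr19} T. Odrzyg\'o\'zd\'z, \emph{Bent walls for random groups in the square and hexagonal model}, arXiv:1906.05417.

\bibitem[Oll04]{Oll04} Y. Ollivier, \emph{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004), 595--679.

\bibitem[Oll05a]{Oll05} Y. Ollivier, \emph{A January 2005 invitation to random groups}, Ensaios Matem\'aticos 10, Sociedade Brasileira de Matem\'atica, 2005.

\bibitem[Oll05b]{Oll05b} Y. Ollivier, \emph{Cogrowth and spectral gap of generic groups}, Ann. Inst. Fourier 55 (2005), 289--317.

\bibitem[Oll07]{Oll07} Y. Ollivier, \emph{Some small cancellation properties of random groups}, Internat. J. Algebra Comput. 17 (2007), 37--51.

\bibitem[Ols92]{Ols92} A. Yu. Ol'shanskii, \emph{Almost every group is hyperbolic}, Internat. J. Algebra Comput. 2 (1992), 1--17.

\bibitem[Opp26]{Opp26} I. Oppenheim, \emph{The property (T) threshold for random groups and Banach fixed point properties}, arXiv:2609.21255.

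\bibitem[Tsa21]{Tsa21} T.-H. Tsai, \emph{Density of random subsets and applications to group theory}, arXiv:2104.09192.

\end{thebibliography}

\end{document}
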